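\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\T}{\mathsf T}
\newcommand{\E}{\mathsf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\db}{\overline\partial}

\title{Donaldson-Thomas virtual classes on compact complex\\ Calabi-Yau four-folds}
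\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact complex four-fold with a holomorphic volume form, not necessarily projective or K\"ahler. We construct a deformation invariant virtual class on every compact moduli space of simple coherent sheaves on $X$. It has integer coefficients, twisted by the orientation system. For stable bundles on a K\"ahler four-fold it equals the gauge-theoretic class of Cao and Cao-Leung. For oriented projective Gieseker moduli spaces it equals the class of Borisov-Joyce. Finally, when $X$ has holonomy $SU(4)$, we identify every Gieseker moduli space without strictly semistable sheaves, together with its virtual class, with a compact open set of smooth solutions of the Donaldson-Thomas equations.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns virtual fundamental classes for moduli spaces of sheaves on Calabi-Yau four-folds. Donaldson and Thomas \cite{DT} found a complex version of the anti-self-duality equation on such manifolds. Cao \cite[Theorem 5.3]{Cao} (see also \cite{CL}) used it to construct a deformation invariant virtual class under three hypotheses: the four-fold is projective, the Gieseker moduli space consists of slope-stable bundles, and an orientation is given. Borisov and Joyce \cite{BJ} then constructed a class without the second hypothesis, using derived algebraic geometry. Oh and Thomas \cite{OT1,OT2} lifted it to the Chow group after inverting $2$. These later constructions need the four-fold to be algebraic, and they make no use of the instanton equation. We remove the algebraicity, and we recover the instanton equation for singular sheaves.

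\medskip\noindent
\textbf{Notation and convention}. A \emph{Calabi-Yau four-fold} is a compact connected complex four-fold $X$ with a nowhere vanishing holomorphic four-form $\Omega$. A \emph{family} is a proper smooth holomorphic map $\mathcal X\to B$ with such fibres and with a trivialization of $K_{\mathcal X/B}$.

A \emph{moduli space} $M$ is a Hausdorff open subspace, possibly non-reduced, of the analytic moduli space of simple coherent sheaves \cite{KO}, on which
\[ r=2-\chi(\F,\F) \]
is constant. Relative moduli spaces $\M\to B$ are defined in the same way. Locally they carry flat families of sheaves which are universal deformations at every point. For polarized $X$, we write $\M_c^o\subseteq\M_c\subseteq\overline{\M}_c$ for the moduli spaces of slope-stable bundles, Gieseker stable sheaves and Gieseker semistable sheaves with Chern character $c$. Torsion sheaves are allowed.

We abbreviate $\Ext^i(\F,\F)$ to $\Ext^i$. The Serre pairing and its real part are
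\[ Q(\alpha,\beta)=\int_X \operatorname{tr}(\alpha\circ\beta)\wedge\Omega,\qquad q=\operatorname{Re}Q. \]
The maximal $q$-positive real subspaces $\Ext^2_+\subseteq\Ext^2$ form a contractible set. Their orientations define a rank one local system $\Z_o$ on $M$, and an \emph{orientation} of $M$ is a trivialization of $\Z_o$.

\medskip
Our first result assumes only compactness.

\begin{theorem}[Theorem \ref{thm:main}]\label{A}
Every compact moduli space $M$ on a Calabi-Yau four-fold has a virtual fundamental class $[M]^{vir}\in H_r(M,\Z_o)$.

If $\M\to B$ is a proper relative moduli space for a family over a connected complex space $B$, then the image of $[M_b]^{vir}$ in $H_r(\M,\Z_o)$ does not depend on $b\in B$.
\end{theorem}

The class agrees with both earlier homology classes, without inverting $2$. Here and below, equalities of virtual classes use the identifications of orientation systems given by the proofs.

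\begin{theorem}[Propositions \ref{prop:gauge} and \ref{prop:BJ}]\label{B}
Let $M$ be a compact moduli space.

$(1)$ If $X$ is K\"ahler and $M$ consists of slope-stable bundles, then $[M]^{vir}$ is the localized Euler class of the $DT_4$ equations.

$(2)$ If $X$ is projective and $M=\M_c=\overline{\M}_c$ is oriented, then $[M]^{vir}$ is the Borisov-Joyce class in $H_r(M,\Z)$.
\end{theorem}

Case (1) looks much more special than case (2). For holonomy $SU(4)$ it contains case (2).

\begin{theorem}[Theorem \ref{thm:inst}]\label{C}
Let $X$ be polarized with $H^1(\cO_X)=H^2(\cO_X)=0$, and let $\M_c=\overline{\M}_c$. A composite of four Seidel-Thomas twists identifies $\M_c$ with a compact open subset $Z$ of a moduli space of smooth irreducible solutions of the $DT_4$ equations. The Euler class of these equations along $Z$ is $[\M_c]^{vir}$.
\end{theorem}

Thus on such a four-fold the Borisov-Joyce invariants of Hilbert schemes, of stable torsion sheaves and of stable sheaves of any rank are virtual counts of smooth instantons, with no bubbling.

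\begin{remark} ${}$\\
1. A continuous family of polarized Calabi-Yau four-folds, as in \cite{Cao}, is locally pulled back from the polarized Kuranishi family. The relative Gieseker moduli space is proper over that family, so Theorem \ref{A} applies wherever there are no strictly semistable sheaves.\\
2. We do not claim that $\Z_o$ is trivial. Joyce and Upmeier \cite{JU} give a sufficient condition for projective $X$, and Karpov \cite{Ka} gives a non-orientable example with non-compact $X$.\\
3. We define no invariants in the presence of strictly semistable sheaves. In Theorem \ref{C}, $Z$ is a union of connected components of the instanton moduli space. We do not know whether it is the whole space, nor whether the theorem extends to $h^{0,1}(X)=1$.
\end{remark}

\noindent
\textbf{Earlier work}. Halving the obstruction space by a real form goes back to \cite{DT,Cao,BJ}, and the Chern-Weil identity behind it is due to Lewis \cite{Le}. Our global chart is modelled on the global complex Kuranishi charts of Oh and Thomas \cite{OT2}. They use a projective embedding of $M$ and algebraic Darboux charts. We replace these by a smooth embedding and by the estimate of Proposition \ref{prop:iso}. The role of the Hodge locus in algebraic families is studied in \cite{BKP,Pa}.

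Cao and Leung \cite{CL} gave local evidence that their class agrees with that of \cite{BJ}. Theorem \ref{B} proves this. The analogous comparison for perfect obstruction theories is due to Li-Tian and Siebert; see \cite{Si}.

Joyce and Song \cite{JS} used Seidel-Thomas twists to turn sheaves into simple bundles. The possible loss of stability is noted in \cite[Section 9.3]{Cao}. Stability of the relevant kernel sheaves was proved by Butler on curves \cite{Bu}, by Ein-Lazarsfeld-Mustopa and Rekuski in rank one \cite{ELM,Re}, and in \cite{Surf} on surfaces. We prove the statement needed for Theorem \ref{C} by following the strategy of \cite{Bu,Re}.

\medskip\noindent
\textbf{Content of the paper}. Section 2 recalls the $*_4$ operator and gives a substitute for it on families of sheaves. Section 3 describes the local structure of moduli spaces. Section 4 proves Theorem \ref{A}, Section 5 proves Theorem \ref{B}, and Section 6 proves Theorem \ref{C}.

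\section{The $*_4$ operator}

\subsection{Bundles}\label{sec:bundles}
In this subsection $X$ has a Ricci-flat K\"ahler metric, and $E$ is a Hermitian bundle which admits a holomorphic structure. After scaling $\Omega$, the formula $Q(\alpha,*_4\beta)=\langle\alpha,\beta\rangle_{L^2}$ defines an antilinear involution of $\Omega^{0,2}(\End E)$. Its eigenprojections satisfy
\[ q(\alpha,\alpha)=\|\pi_+\alpha\|^2-\|\pi_-\alpha\|^2. \]
The \emph{$DT_4$ equations} for a unitary connection $A$ are
\begin{equation}\label{DT4}
\pi_+F_A^{0,2}=0,\qquad i\Lambda F_A=\text{constant}\cdot \operatorname{id}_E .
\end{equation}
By Chern-Weil theory, $Q(F_A^{0,2},F_A^{0,2})$ is independent of $A$, hence zero. So the first equation is equivalent to $F_A^{0,2}=0$ \cite{Le}, and the irreducible solutions are the slope-stable holomorphic structures \cite{UY}.

We use $L^2_k$ connections with $k$ large. Regard the second equation as taking values in the self-adjoint endomorphisms whose trace has mean zero. It is then transverse on the space of irreducible connections modulo gauge, and it cuts out a Hilbert manifold $\N$ with $T_A\N=\ker\db_A^*\subseteq\Omega^{0,1}(\End E)$. Put $\sigma(A)=F_A^{0,2}$. This is a section of a Hilbert bundle on $\N$, and its derivative for the Coulomb connection is $\db_A$.

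Near a solution $A$, complex gauge transformations identify $\N$ with a neighbourhood of zero in the slice $\{\db_A+\alpha:\db_A^*\alpha=0\}$. These charts have holomorphic transition maps. In them $\sigma=\db_A\alpha+\alpha\wedge\alpha$, and its zero space is the moduli space of stable bundles, including the non-reduced structure. It lies locally in a finite dimensional complex submanifold. For these standard facts see \cite[Chapter 4]{LT} and \cite{Mi}.

\subsection{General coherent sheaves}
Let $M$ be a compact moduli space. A function on $M$ is \emph{smooth} if it is locally the restriction of a smooth function on an ambient complex manifold. Everything below applies equally to a proper relative moduli space over a closed disc.

\begin{definition}
A \emph{linear model} consists of smooth real Hilbert bundles $\T,\E$ on $M$, a symmetric form $q$ identifying $\E$ with its dual, and a map $a:\T\to\E$ whose image in each fibre is closed and isotropic. At each point it comes with identifications
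\[ \ker a=\Ext^1,\qquad (a\T)^\perp/a\T=\Ext^2, \]
the second of which preserves $q$. We view it as the self-dual complex $\T\xrightarrow{a}\E\xrightarrow{a^\dagger}\T^*$ in degrees $1,2,3$.

An \emph{equivalence} from a finite rank model to another model is a smooth chain map $\phi$ which induces the identity on $\Ext^1$ and $\Ext^2$, and for which $\phi^\dagger\phi$ is chain homotopic to the identity.
\end{definition}

The role of $*_4$ is played by a \emph{splitting}, that is, a $q$-orthogonal decomposition $\E=\E_+\oplus\E_-$ into positive and negative definite subbundles. Splittings exist by spectral decomposition of $q$ in an auxiliary metric. Any two are joined by a path, since the negative summands are the graphs of the strict contractions $\E_-\to\E_+$.

Use the norm defined by a splitting. On isotropic vectors $\|\pi_+u\|=\|\pi_-u\|$. Hence $\pi_+a$ has kernel $\Ext^1$ and closed image. Its cokernel $\E_+\cap(a\T)^\perp$ is a maximal positive subspace of $\Ext^2$, by Hodge decomposition. So $\pi_+a$ is Fredholm of index $r$, and the orientation system of its index bundle is $\Z_o$.

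\medskip\noindent
\textbf{Standard models}. Let $\pi:X\times M\to M$ be the projection. The local universal families form a twisted sheaf $\F$, so $R\pi_*R\mathcal Hom(\F,\F)$ is defined globally. It is perfect by Grauert's theorem. Extend scalars to the soft sheaf $\mathcal C$ of smooth complex functions on $M$. Perfect complexes of $\mathcal C$-modules are represented by bounded complexes of smooth vector bundles \cite[Expos\'e II, 2.3]{SGA}. Morphisms out of such complexes are homotopy classes of chain maps, because vector bundles are projective $\mathcal C$-modules.

We obtain a complex in degrees $0,\dots,4$. Its first and last differentials have constant rank, because the sheaves are simple. Its truncation
\[ P=(P^1\xrightarrow{\partial}P^2\xrightarrow{\partial}P^3) \]
is therefore a complex of vector bundles, with a symmetric Serre pairing which is non-degenerate on cohomology. A finite rank model is \emph{standard} if its identifications come from a homotopy equivalence with $P$ that preserves the real pairings up to homotopy. Any two standard models are related by an equivalence.

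\begin{lemma}\label{lem:model}
Standard models exist. If $X$ is K\"ahler and $M$ consists of slope-stable bundles, a standard model has an equivalence to the Dolbeault model
\[ \T=\ker\db_A^*\subseteq L^2_1\,\Omega^{0,1}(\End E),\qquad \E=L^2\,\Omega^{0,2}(\End E),\qquad a=\db_A . \]
\end{lemma}
\begin{proof}
The first part is linear algebra, as in \cite[Proposition 4.1]{OT1}. Represent the inverse of the pairing by a symmetric chain map $\theta:P^\vee[-4]\to P$. Its cone
\[ 0\to P^{3*}\to P^{2*}\oplus P^1\to P^2\oplus P^{1*}\to P^3\to0 \]
is exact. Hence the form $\xi'(\theta_2\xi)+\xi(\partial t')+\xi'(\partial t)$ on pairs $(\xi,t),(\xi',t')$ is non-degenerate on the bundle $\E=(P^{2*}\oplus P^1)/P^{3*}$. Put $\T=P^1$ and $at=(0,t)$. The maps $1$, $(\xi,t)\mapsto\theta_2\xi+\partial t$ and $\theta_3$ form a quasi-isomorphism $\phi$ to $P$ with $\phi\phi^\dagger=\theta$. Now take the real part of the form.

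For bundles, the relative Dolbeault complex represents $R\pi_*\mathcal End(\F)$ together with its pairing. Extending scalars and truncating gives a chain map from $P$ to the Dolbeault model. It is the identity on the $\Ext$ groups and preserves the pairings up to homotopy, as required.
\end{proof}

\section{Local Kuranishi structure}

In this section $B$ is a point or a disc, and $\M\to B$ is a connected proper relative moduli space. We shrink the disc slightly when compactness is needed. Choose a smooth trivialization $\mathcal X\cong X\times B$ for which each $\{x\}\times B$ is holomorphic \cite[Proposition 9.5]{Vo}, shrinking $B$ further if necessary. Define the holomorphic function
\[ w(b)=-8\pi^2\int_X ch_2(\F)\wedge\Omega_b . \]

\noindent
\textbf{The obstruction map}. Near a point $x$, embed $\M$ in $V\times B$, where $V$ is a complex manifold. Let $I=(z_1,\dots,z_m)$ be its ideal and $\m$ the maximal ideal. The obstruction \cite[IV.3.1]{Il} to extending the universal family over $\cO/\m I$ is an element $\sum\xi_k\otimes z_k$ of $\Ext^2\otimes I/\m I$. It defines
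\[ \ob_x:(I/\m I)^*\longrightarrow\Ext^2 . \]
By universality, $\ob_x\nu=0$ exactly when the small extension defined by $\nu$ splits over $B$. That is, $\ker\ob_x$ is the image of the derivative $d:T_xV\to(I/\m I)^*$.

The next proposition extends the identity of Lewis to arbitrary sheaves.

\begin{proposition}\label{prop:iso}
Put $\xi=\sum z_k\xi_k$. Then $Q(\xi,\xi)=w+o(|z|^2)$ on $V\times B$ at $x$. In particular, $w$ vanishes on the image of $\M$.
\end{proposition}
\begin{proof}
Let $\gamma(\tau)$ be a holomorphic arc in $V\times B$ with $\gamma(0)=x$ and $\gamma^*I\subseteq(\tau^n)$, where $n\geq1$. We claim that along $\gamma$,
\begin{equation}\label{arc}
Q(\xi,\xi)-w=O(\tau^{2n+1}).
\end{equation}
Put $R_n=\C[\tau]/\tau^n$. The arc gives a flat family $\F_n$ over $R_n$. By functoriality, its obstruction to extending over $R_{n+1}$ is the coefficient of $\tau^n$ in $\xi\circ\gamma$.

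Let $\mathcal A$ be the de Rham algebra of $X$ over $\C[[\tau]]$, modulo the ideal generated by the $(1,0)$-forms of the varying complex structure. Then $\mathcal A/\tau^n$ is a fine resolution of the structure sheaf of the family over $R_n$. The functional $\alpha\mapsto\int\alpha\wedge\Omega_\tau$ is well defined on $\mathcal A$ and vanishes on exact elements.

We represent $\F_n$ by a superconnection, following Block \cite[Sections 3--4]{Bl}. After extension of scalars to $\mathcal A^0/\tau^n$, the perfect complex $\F_n$ is represented by a bounded complex of smooth bundles $E^\bullet\otimes R_n$. Block's transfer theorem is stated for general differential graded algebras. It completes the differential to a superconnection of total degree one and square zero, representing $\F_n\otimes^L\mathcal A/\tau^n$. Lift this arbitrarily to a superconnection $D$ of degree one over $\mathcal A$. Then
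\[ D^2=\tau^n\beta+O(\tau^{n+1}). \]
The class of $\beta$ is the obstruction: both are the class which joins the top two cohomology sheaves of $\F_n\otimes^L_{R_{n+1}}R_n$. Hence
\[ \int_X\operatorname{str}(D^2D^2)\wedge\Omega_\tau=Q(\xi,\xi)+O(\tau^{2n+1}). \]
The variation of $\operatorname{str}(D^2D^2)$ in a direction $\alpha$ is $2\db\operatorname{str}(\alpha D^2)$. So the integral is independent of $D$. Taking for $D$ an ordinary connection on each $E^i$ shows that it equals $w$. This proves \eqref{arc}.

If the proposition failed, $x$ would lie in the closure of the semianalytic set $\{|Q(\xi,\xi)-w|>\epsilon|z|^2\}$ for some $\epsilon>0$. The curve selection lemma gives a real analytic arc from $x$ into this set. Its complexification contradicts \eqref{arc}: take $n$ to be the order of $z\circ\gamma$, or let $n\to\infty$ if $z\circ\gamma=0$.
\end{proof}

\noindent
\textbf{Smooth embeddings}. Call two smooth maps on $V\times B$ \emph{congruent} if, in local coordinates, their difference is a smooth linear combination of the $\operatorname{Re}z_k$ and $\operatorname{Im}z_k$. By Hadamard's lemma, congruence is preserved by composition with smooth maps and by holomorphic changes of $V$.

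An \emph{embedding} $\M\subseteq Y\times B$, with $Y$ a smooth manifold, is an injective map given locally by mutually congruent smooth embeddings $V\times B\to Y\times B$ over $B$. One with $Y=\R^N$ is given by the functions $(\rho_i,\rho_i\zeta_i)$, where the $\rho_i$ are bump functions for a finite cover and $\zeta_i$ are coordinates on $V_i$.

Locally $Y\times B\cong V\times\R^l\times B$. The functions $\operatorname{Re}z_k$, $\operatorname{Im}z_k$ and the coordinates of $\R^l$ generate a globally defined ideal $\I$ of smooth real functions. Put
\[ N_x=(\I_x/\m\I_x)^*,\qquad d:T_xY\to N_x . \]
The kernel of $d$ is the Zariski tangent space $\Ext^1$ of the fibre. Pulling back functions from $V\times B$ gives a map $N_x\to(I/\m I)^*$. A congruent choice of projection changes this map by one with values in $d(T_xV)$. We therefore get a well defined real linear map
\[ \ob_x:N_x\to\Ext^2,\qquad \ker\ob_x=d(T_xY). \]

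Extend a linear model smoothly to a neighbourhood of $\M$ in $Y\times B$. A section $\kappa\in\I\cdot\Gamma(\E)$ has a leading term $\kappa_x:N_x\to\E_x$ at each $x\in\M$.

\begin{definition}
A \emph{Kuranishi pair} consists of $f:TY\to\T$ and $\kappa\in\I\cdot\Gamma(\E)$ such that, at each $x\in\M$:

(i) $\kappa_xd=af$;

(ii) $f$ restricts to the identity of $\Ext^1=\ker d$;

(iii) $\kappa_x$ has image in $(a\T)^\perp$ and induces $\ob_x$.

\noindent
A \emph{gauge fixing} for the pair consists of $p:\T\to TY$ and $\eta\in\I\cdot\Gamma(TY)$ with $\eta_xd+pf=1$ along $\M$.
\end{definition}

\begin{lemma}\label{lem:pair}
Every standard model has a Kuranishi pair, and every Kuranishi pair has a gauge fixing. Both sets of choices are convex.
\end{lemma}
\begin{proof}
The conditions are pointwise and affine. So the sets are convex, and by partitions of unity it suffices to work locally.

On a small Stein open set, let $(P,\partial)$ be a free complex representing $R\pi_*R\mathcal Hom(\F,\F)$. Take the Atiyah class of $\F$ with values in the truncated relative cotangent complex $[I/I^2\to\Omega_V|_\M]$. It induces the Kodaira-Spencer and obstruction maps \cite[Sections 3--4]{BuF}, whose signs we fix by the Dolbeault description above. It is represented by
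\[ (f,\kappa)\in(P^1\otimes\Omega_V)\oplus(P^2\otimes I/I^2),\qquad \partial f=d\kappa,\quad \partial\kappa=0 . \]
Lift $\kappa$ to $P^2\otimes I$, pull the pair back to $Y\times B$, and map it to the standard model. This is a Kuranishi pair.

Let $u=(u_1,\dots,u_n)$ be local generators of $\I$. By (ii), $(du,f):TY\to\R^n\oplus\T$ is injective along $\M$. Take a smooth left inverse $(h,p)$ and put $\eta=h(u)$.
\end{proof}

\section{Virtual cycle construction}

We recall the localized Euler class of a smooth Fredholm section $s$ with compact zero set $Z$ \cite{Br}. Near $Z$, choose a finite rank subbundle $W$ to which $s$ is transverse. The pullback of the Thom class of $W$ to the manifold $s^{-1}(W)$ is dual to a class $e(s)\in H_{\operatorname{ind}s}(Z)$, with coefficients in the orientation system of the index. Here $Z$ will be a compact polyhedron. The class is unchanged by restricting to the zero set of a transverse component of $s$. For a homotopy with compact total zero set, the classes at the two ends agree in the homology of that set.

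Choose an embedding, a linear model with a splitting, a Kuranishi pair and a gauge fixing. On the total space of $\T$, define
\begin{equation}\label{s}
s(y,t)=\big(\pi_+(\kappa(y)+at),\ \eta(y)-pt\big)\in\E_+\oplus TY,\qquad y\in Y\times B,\ t\in\T_y .
\end{equation}
At $(x,0)$ with $x\in\M$, its derivative along the fibre over $B$ is
\[ (v,t)\mapsto\big(\pi_+a(fv+t),\ v-p(fv+t)\big). \]
This is Fredholm of index $r$, with orientation system $\Z_o$.

\begin{lemma}\label{lem:est}
Let $B^+=\{\operatorname{Re}w\geq0\}$, and let $u$ be a tuple of generators of $\I$ near $x\in\M$. There is $\epsilon>0$ such that
\[ |s(y,t)|\geq\epsilon\,(|u(y)|+|t|) \]
for all $y\in Y\times B^+$ near $x$ and all $t$. The same holds uniformly for a path of choices.
\end{lemma}
\begin{proof}
Otherwise there are $y_j\to x$ and $t_j$ with $\lambda_j=|u(y_j)|+|t_j|>0$ and $s(y_j,t_j)/\lambda_j\to0$. Pass to a subsequence so that $u(y_j)/\lambda_j$ converges. Then $\nu(\varphi)=\lim\varphi(y_j)/\lambda_j$ defines $\nu\in N_x$. The vectors $t_j/\lambda_j$ are bounded, and their images under the Fredholm operator $\pi_+a_x$ converge. So a subsequence converges to some $t$. We have $(\nu,t)\neq0$ and
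\[ \pi_+(\kappa_x\nu+at)=0,\qquad \eta_x\nu=pt . \]
Put $\beta=\kappa_x\nu+at$. By (iii) and Proposition \ref{prop:iso},
\[ q(\beta,\beta)=q(\ob_x\nu,\ob_x\nu)=\lim\operatorname{Re}w(y_j)/\lambda_j^2\geq0 . \]
Since $\beta\in\E_-$, it follows that $\beta=0$. Hence $\ob_x\nu=0$, so $\nu=dv$ for some $v$, and $a(fv+t)=0$ by (i). By (ii) we can change $v$ by an element of $\ker d$ so that $t=-fv$. Then
\[ 0=\eta_x\nu-pt=(\eta_xd+pf)v=v . \]
So $(\nu,t)=0$, a contradiction. For a path of choices, also pass to a subsequence along which the parameter converges.
\end{proof}

When $B$ is a point we have $w=0$. Hence, after shrinking $Y$ around $M$, the zero set of $s$ is $M$.

\begin{definition}
The \emph{virtual fundamental class} is $[M]^{vir}=e(s)\in H_r(M,\Z_o)$, where $s$ is formed with a standard model on each connected component of $M$.
\end{definition}

\noindent
\textbf{Independence of the auxiliary data}. Fix the embedding and the linear model on $M$. Any two extensions of the model, splittings and Kuranishi pairs are joined by a path. The proof of Lemma \ref{lem:pair} gives a gauge fixing along the whole path, and by convexity we can prescribe it at both ends. By Lemma \ref{lem:est} the resulting homotopy has zero set $M\times[0,1]$. So $e(s)$ does not change.

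\medskip\noindent
\textbf{Independence of the embedding}. It suffices to compare $Y$ with $Y\times Y'$, where $M\subseteq Y'$ is a second embedding. The local extensions $Y\to Y'$ of the latter are congruent modulo $\I$. Average them in a Euclidean space containing $Y'$, and retract to $Y'$. The graph of the resulting map is a copy of $Y$ containing $M$. If $u$ is the normal coordinate on a tubular neighbourhood of the graph, the new ideal is $(\I,u)$. Pull back the Kuranishi pair, and use the gauge fixing $(p\oplus0,\eta\oplus u)$. The new section is $s\oplus u$, which has the same Euler class.

\medskip\noindent
\textbf{Independence of the linear model}. This follows from the next lemma, which we will also use in infinite rank.

\begin{lemma}\label{lem:equiv}
Let $\phi:(\T,\E,a)\to(\T',\E',a')$ be an equivalence between linear models which both have Kuranishi pairs. Then the two sections \eqref{s} have the same Euler class.
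\end{lemma}
\begin{proof}
Let $\psi:\T'\to\T$ be the first component of $\phi^\dagger$, so that $a\psi=\phi_2^\dagger a'$. Averaging a homotopy with its adjoint gives $k:\E\to\T$ with
\[ 1-\psi\phi_1=ka,\qquad 1-\phi_2^\dagger\phi_2=ak+(ak)^\dagger . \]
Enlarge the second model to
\[ \T''=\T'\oplus\E,\qquad \E''=\E'\oplus\E\oplus\E,\qquad a''(t,u)=(a't,u,0), \]
where the two new copies of $\E$ in $\E''$ are isotropic and are paired by $q$. The added summand is acyclic, so $\pi_+a$ is invertible on it. Adding it does not change the Euler class. Define
\[ \tilde\phi_1=(\phi_1,a),\qquad \tilde\phi_2=(\phi_2,1,(ak)^\dagger),\qquad \tilde\psi(t,u)=\psi t+ku . \]
Then $\tilde\phi_2^\dagger(e,u,v)=\phi_2^\dagger e+aku+v$. Using $a^\dagger a=0$, we find
\[ a''\tilde\phi_1=\tilde\phi_2a,\qquad \tilde\phi_2^\dagger\tilde\phi_2=1,\qquad \tilde\psi\tilde\phi_1=1,\qquad a\tilde\psi=\tilde\phi_2^\dagger a'' . \]
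So the enlarged model is the orthogonal direct sum of the first model and $\ker\tilde\psi\to\ker\tilde\phi_2^\dagger$. The second summand is acyclic, because $\phi$ is an isomorphism on the $\Ext$ groups. By independence of the auxiliary data, we may use a splitting which respects this sum, together with the Kuranishi pair and gauge fixing of the first model. The section is then $s$ plus an invertible linear map.
\end{proof}

\noindent
\textbf{Deformation invariance}. Any two points of a connected complex space are joined by a chain of small holomorphic discs. So we may assume that $B$ is a disc, and treat each component of $\M$ separately. Form the section \eqref{s} over $Y\times B$. The ideal $\I$ restricts to the ideal of each fibre $M_b$, and the obstruction maps are compatible with this restriction. Thus $s$ restricts to a section defining $[M_b]^{vir}$.

Suppose $w\equiv0$. Then $B^+=B$, and Lemma \ref{lem:est} shows that the zero set of $s$ over a line segment in $B$ is the part of $\M$ over that segment. This is compact, so the classes at the two ends agree in $H_r(\M,\Z_o)$.

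Suppose $w\not\equiv0$. Then $M_b$ is empty unless $w(b)=0$. Each zero $b$ of $w$ is the end of a real analytic arc on the rest of which $w$ is real and positive. The arc lies in $B^+$, so the total zero set over it is $M_b$, and the zero set at the other end is empty. Hence $[M_b]^{vir}=0$ for all $b$.

\medskip
Collecting these steps gives the main theorem.

\begin{theorem}\label{thm:main}
The class $[M]^{vir}\in H_r(M,\Z_o)$ is defined for every compact moduli space on a Calabi-Yau four-fold, and it is independent of the choices made above. For a proper relative moduli space $\M$ over a connected base, the image of $[M_b]^{vir}$ in $H_r(\M,\Z_o)$ is independent of $b$. \qed
\end{theorem}

Applying this to the family $(X,e^b\Omega)$, $b\in\C$, shows that rescaling $\Omega$ does not change the class.

\section{Comparison with earlier virtual cycles}

\begin{proposition}\label{prop:gauge}
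Let $X$ be K\"ahler and let $M$ be a compact moduli space of slope-stable bundles. Then $[M]^{vir}$ is the Euler class of the equations \eqref{DT4} along $M$.
\end{proposition}
\begin{proof}
We work on one component of $M$, so the smooth bundle $E$ is fixed. The second equation in \eqref{DT4} is transverse, so the class in question is $e(\pi_+\sigma)$ on a neighbourhood of $M$ in $\N$.

Embed $M$ in $Y=\R^N$. The inclusion $M\to\N$ extends locally to maps $Y\to V\to\N$ whose second arrow is holomorphic. These are congruent modulo $\I$. Average them in a Hilbert space containing $\N$ and retract to $\N$. This gives a smooth map $g:Y\to\N$ near $M$, congruent to each of them. Similarly, local holomorphic retractions of $\N$ onto Kuranishi submanifolds and a partition of unity give $j:\N\to Y$ near $M$ with $j\circ g\equiv\operatorname{id}$ modulo $\I$. Put
\[ \T=g^*T\N,\quad a=\db_{g(y)},\quad f=dg,\quad \kappa=\sigma\circ g,\quad p=dj,\quad \eta(y)=y-j(g(y)), \]
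and let $\E$ be the pullback of the bundle of $L^2_{k-1}$ forms of type $(0,2)$.

Since $M$ is the zero space of $\sigma$, we have $\kappa\in\I\cdot\Gamma(\E)$. Condition (i) and the gauge fixing condition follow from the chain rule, and (ii) holds because $g$ extends the inclusion. For a holomorphic local extension, $\kappa$ is the curvature of a lift of the universal $\db$-operator. Its leading term is closed by the Bianchi identity and represents the obstruction. Passing to the congruent map $g$ changes the leading term by a map into $a\T$. So (iii) holds.

Lemma \ref{lem:est} applies in these Sobolev norms: of the splitting, its proof uses only that $\pi_+a$ is Fredholm and that $q$ is negative definite on $\E_-$.

For small $t$ put $A=\exp_{g(y)}t$ and
\[ \tilde s(y,t)=\big(\pi_+\sigma(A),\ y-j(A)\big), \]
identifying fibres by parallel transport. The map $(y,t)\mapsto(A,y-j(A))$ is injective on $M$, and its derivative $(v,t)\mapsto(fv+t,v-p(fv+t))$ is invertible there. So it is a diffeomorphism near $M$, and $e(\tilde s)=e(\pi_+\sigma)$. By Taylor's theorem, $\tilde s=s+O(|t|^2)$. By Lemma \ref{lem:est}, the linear homotopy from $s$ to $\tilde s$ has no zeros near $M$ other than $M$. Hence $e(\tilde s)=e(s)$.

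It remains to pass to the Sobolev norms of Lemma \ref{lem:model}. Replace the gauge fixing by one chosen for that model. Take a finite rank subbundle $W$ of $L^2_{k-1}$ self-dual forms which surjects onto $\operatorname{coker}\pi_+a$. The operator $\pi_+\db_A\oplus\db_A^*$ is elliptic, so the finite dimensional reduction
\[ \{(y,t):\pi_+(\kappa(y)+at)\in W\} \]
is the same for $t\in L^2_k$ and for $t\in L^2_1$. Thus $e(s)$ is the class of the Dolbeault model. By Lemmas \ref{lem:model} and \ref{lem:equiv} it equals $[M]^{vir}$.
\end{proof}

Now let $X$ be projective and let $M=\M_c=\overline{\M}_c$ be oriented. We use two results of Oh and Thomas.

\smallskip
(a) The obstruction theory of $M$, with its Serre pairing, is represented by a self-dual complex $\T\to\E\to\T^*$ of algebraic vector bundles. The first two terms give a perfect obstruction theory, whose Behrend-Fantechi cone $C\subseteq\E$ is isotropic \cite[Propositions 4.1--4.3]{OT1}.

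(b) The Borisov-Joyce class is the intersection $C\cdot\E_-\in H_r(M,\Z)$ of this cone with the negative summand of a real structure on $\E$ \cite[Introduction and Theorem 8.1]{OT2}.

\begin{proposition}\label{prop:BJ}
In this situation $[M]^{vir}=C\cdot\E_-$.
\end{proposition}
\begin{proof}
Take for $Y$ a projective space containing $M$, and use the standard model in (a). Glue the Kuranishi pair from local holomorphic representatives of the obstruction theory. Consider the deformation of $Y$ to the normal cone $C_{M/Y}$, with parameter $\lambda$. For real $\lambda$, the sections $\kappa/\lambda$ and $\eta/\lambda$ extend continuously to $\lambda=0$. So $\lambda^{-1}s(y,\lambda t)$ extends there as
\[ s_0(\nu,t)=\big(\pi_+(\kappa_x\nu+at),\ \eta_x\nu-pt\big)\quad\text{on }C_{M/Y}\times_M\T . \]
By Lemma \ref{lem:est}, the total zero set over $[0,1]$ is $M\times[0,1]$. The deformation space is flat, so the fundamental class of $Y$ specializes to that of $C_{M/Y}$. Therefore $[M]^{vir}$ is the cap product of $[C_{M/Y}\times_M\T]$ with the pullback of the Thom class by $s_0$.

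By \cite{BF}, a local holomorphic representative $(f,\kappa)$ makes $(\nu,t)\mapsto\kappa_x\nu+at$ into a $TY$-torsor $C_{M/Y}\times_M\T\to C$, where $v\in TY$ acts by adding $(dv,-fv)$. Two representatives differ locally by a homotopy $(hd,ah)$. Hence the glued pair differs locally from a holomorphic one by a continuous shear $(\nu,t)\mapsto(\nu,t+h\nu)$. The function $\eta_x\nu-pt$ trivializes the torsor. So
\[ (\nu,t)\longmapsto(\kappa_x\nu+at,\ \eta_x\nu-pt) \]
is a homeomorphism $C_{M/Y}\times_M\T\to C\times_MTY$. Locally it is a holomorphic isomorphism composed with shears, so it preserves fundamental classes, including multiplicities. It carries $s_0$ to $(\beta,v)\mapsto(\pi_+\beta,v)$, whose localized Euler class is $C\cdot\E_-$.
\end{proof}

\section{Compactification by stable bundles}

In this section $X$ is projective. Replacing the polarization by a multiple, we assume that $\cO(1)$ is very ample, of degree $h$. For $n\gg0$, define the kernel sheaf $K_n(\F)$ by
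\[ 0\to K_n(\F)\to H^0(\F(n))\otimes\cO_X\to\F(n)\to0 . \]

\subsection{Bounds on sections}
Let $G$ be torsion-free. Let $\Gamma$ be a general intersection of three hyperplanes, a curve with $\chi(\cO_\Gamma)=-3h/2$. Restricting to one hyperplane at a time gives
\begin{equation}\label{curve}
h^0(G)\leq\sum_{j\geq0}\binom{j+2}{2}h^0(G_\Gamma(-j)).
\end{equation}
We use two standard theorems.

\smallskip
(GM) If $G$ is slope-semistable, consecutive Harder-Narasimhan slopes of $G_\Gamma$ differ by at most $h$ \cite[Theorem 3.1.2]{HL}.

(LS) Fix a Hilbert polynomial and take $n\gg0$. Let $\F$ be stable with this polynomial and of multiplicity $\rho$. Every subsheaf $\F'$ of multiplicity $0<\rho'<\rho$ satisfies $h^0(\F'(n))<(\rho'/\rho)\,h^0(\F(n))$ \cite[Theorem 4.4.1]{HL}.

\begin{lemma}\label{lem:sec}
$(1)$ If $G$ is slope-semistable of rank at most $R$ and slope $mh$ with $m\geq1$, then
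\[ h^0(G)\leq\big(m^3/24+C_Rm\big)\deg G, \]
where $C_R$ depends only on $R$ and $h$.

$(2)$ If $G$ is torsion-free and globally generated, and $\mu_{max}(G)\leq\alpha h$ with $\alpha>0$, then
\[ h^0(G)-\rk G\leq\binom{l+3}{3}\deg G,\qquad l=\Big\lfloor\alpha+\frac{\deg G}{\alpha h}\Big\rfloor . \]
In particular, such a $G$ is trivial if $\deg G=0$.
\end{lemma}
\begin{proof}
(1) By (GM), all slopes of $G_\Gamma$ are within $Rh$ of $mh$. Hence, outside a bounded range of values of $j-m$, the number $h^0(G_\Gamma(-j))$ equals $h(m-j-\frac32)\rk G$ for $j<m$ and vanishes for $j>m$. Within that range it is bounded. So the sum \eqref{curve} is $h\rk G\cdot(m^4/24+O(m^2))$.

(2) All Harder-Narasimhan factors $G_i$ of $G$ have non-negative degree. Suppose that $l_i$ of the Harder-Narasimhan slopes of $G_{i,\Gamma}$ exceed $\alpha h$. The corresponding subbundle has degree at least $l_i\alpha h$, and so does its preimage in $G_\Gamma$. Quotients of $G_\Gamma$ have non-negative degree, so $l_i\alpha h\leq\deg G$. By (GM), $\mu_{max}(G_{i,\Gamma})\leq(\alpha+l_i)h$. Thus $h^0(G_\Gamma(-j))=0$ for $j>l$.

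The bundle $G_\Gamma$ contains $\cO_\Gamma^{\rk G}$ with quotient of length $\deg G$. So $h^0(G_\Gamma)\leq\rk G+\deg G$, and $h^0(G_\Gamma(-j))\leq\deg G$ for $j\geq1$. Now apply \eqref{curve}.
\end{proof}

\subsection{Seidel-Thomas twists}

\begin{proposition}\label{prop:stab}
Fix a Hilbert polynomial. For $n\gg0$ and every Gieseker stable $\F$ with this polynomial, $K_n(\F)$ is Gieseker stable. It is slope-stable if $\dim\F\geq3$.
\end{proposition}
\begin{proof}
Put $U=H^0(\F(n))$ and $K=K_n(\F)$. Let $K'\subseteq K$ be saturated with $0<\rk K'<\rk K$, and put $G=(U\otimes\cO_X)/K'$. The sheaf $G$ is globally generated, and $U$ injects into $H^0(G)$. The map $G\to\F(n)$ has torsion-free kernel $K/K'$, so it is injective on the torsion of $G$.

When $\dim\F\geq3$, put $D=\deg\F(n)>0$ and $\lambda=\rk K/D$. Suppose that $\mu(K')\geq\mu(K)$. Then
\begin{equation}\label{destab}
\lambda\deg G\leq\rk K'=\dim U-\rk G,\qquad \deg G<D .
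\end{equation}
In each of the first two cases below we prove
\begin{equation}\label{goal}
\dim U-\rk G\leq\lambda\deg G,\quad\text{with strict inequality if }\deg G>0 .
\end{equation}
Since $\rk K'>0$, this contradicts \eqref{destab}.

\smallskip
\emph{The case $\dim\F=4$.} Let $\F(n)$ have rank $\rho$ and slope $m_0h$. By Riemann-Roch,
\[ \lambda=\frac{\dim U-\rho}{\rho m_0h}=\frac{m_0^3}{24}+O(m_0). \]
The sheaf $G$ is torsion-free. Group its Harder-Narasimhan filtration as $G_1\subseteq G_2\subseteq G$, where the slopes of $G_1$ are at least $m_0h$, those of $G_2/G_1$ lie in $(m_0h/2,m_0h)$, and those of $G/G_2$ lie in $[0,m_0h/2]$.

Since $\deg G<\rho m_0h$, we have $\rk G_1<\rho$. The space $U_1=U\cap H^0(G_1)$ injects into the sections of the image of $G_1$ in $\F(n)$. If $G_1\neq0$, then (LS) gives
\[ \dim U_1-\rk G_1<\rk G_1\,(\dim U/\rho-1)\leq\lambda\deg G_1 . \]

A semistable factor $G'$ of $G_2/G_1$ has rank less than $2\rho$. Its slope is therefore at most $m_0h-1/(2\rho^2)$. By Lemma \ref{lem:sec}(1), there is a constant $\epsilon>0$ such that
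\[ h^0(G')/\deg G'\leq m_0^3/24-\epsilon m_0^2+O(m_0)<\lambda . \]

Lemma \ref{lem:sec}(2) with $\alpha=m_0/2$ gives
\[ h^0(G/G_2)-\rk(G/G_2)\leq\big(m_0^3/48+O(m_0^2)\big)\deg(G/G_2), \]
and the coefficient is less than $\lambda$. All constants depend only on $h$ and the Hilbert polynomial. Adding the three estimates proves \eqref{goal}.

\smallskip
\emph{The case $\dim\F=3$.} Now $D$ is the multiplicity of $\F$, and $\lambda=\dim U/D$ tends to infinity with $n$. The torsion subsheaf $G_1\subseteq G$ is a subsheaf of $\F(n)$ of multiplicity $\deg G_1<D$. By (LS), $h^0(G_1)<\lambda\deg G_1$ unless $G_1=0$. Lemma \ref{lem:sec}(2) with $\alpha=D/h$ bounds $h^0(G/G_1)-\rk G$ by a multiple of $\deg(G/G_1)$ that is independent of $n$. This proves \eqref{goal}.

\smallskip
\emph{The case $\dim\F\leq2$.} Here $\mu(K')\leq0=\mu(K)$, so we may assume $\mu(K')=0$. Then $G$ modulo its torsion has degree zero, and it is trivial by Lemma \ref{lem:sec}(2). Hence there is an exact sequence
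\[ 0\to K'\to U'\otimes\cO_X\to\F'(n)\to0 \]
with $0\neq U'\subsetneq U$ and $0\neq\F'\subseteq\F$. Let $\rho'$ and $\rho$ be the multiplicities of $\F'$ and $\F$. We have $\rho'/\dim U'>\rho/\dim U$, by (LS) if $\rho'<\rho$ and trivially otherwise. Writing $P$ for Hilbert polynomials, we obtain
\[ \frac{P_{K'}}{\rk K'}=P_{\cO_X}-\frac{P_{\F'(n)}}{\dim U'}<P_{\cO_X}-\frac{P_{\F(n)}}{\dim U}=\frac{P_K}{\rk K}. \qedhere \]
\end{proof}

Assume now that $H^1(\cO_X)=H^2(\cO_X)=0$. By Serre duality $H^3(\cO_X)=0$, so every line bundle is spherical. The shifted Seidel-Thomas twist $T_n=T_{\cO(-n)}[-1]$ is then a Fourier-Mukai autoequivalence \cite{ST}. On a bounded family of sheaves, and for $n\gg0$, it sends $\F$ to $K_n(\F)(-n)$, compatibly with flat families \cite[Section 8]{JS}.

\begin{theorem}\label{thm:inst}
Let $H^1(\cO_X)=H^2(\cO_X)=0$ and $\M_c=\overline{\M}_c$. For $0\ll n_1\ll\dots\ll n_4$, the functor $\Phi=T_{n_4}\cdots T_{n_1}$ identifies $\M_c$ with a compact open subspace $Z$ of some $\M^o_{c'}$. The Euler class of the $DT_4$ equations along $Z$ is $[\M_c]^{vir}$. When $\M_c$ is oriented, it is the Borisov-Joyce class.
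\end{theorem}
\begin{proof}
By Proposition \ref{prop:stab}, the first twist gives torsion-free Gieseker stable sheaves, and each later twist gives slope-stable sheaves. Each twist lowers a positive homological dimension by one, so after four twists the sheaves are locally free. An equivalence is injective on isomorphism classes and identifies deformation functors. So $\M_c\to\M^o_{c'}$ is an open immersion, and its image $Z$ is compact. By Section \ref{sec:bundles}, $Z$ is an open set of smooth irreducible solutions of \eqref{DT4}, on finitely many smooth bundles.

The functor $\Phi$ identifies the complexes $R\pi_*R\mathcal Hom$ of the two universal families, together with their compositions. It commutes with derived tensor products over the base, so it also identifies the Kodaira-Spencer and obstruction maps. The two traces are trivializations of the same sheaf $\mathcal Ext^4_\pi$. Their ratio is a holomorphic function on a compact space, so its values are locally constant. On each component we absorb it by rescaling $\Omega$. The two families then have the same standard models and Kuranishi pairs, so $[\M_c]^{vir}=[Z]^{vir}$. Now apply Propositions \ref{prop:gauge} and \ref{prop:BJ}.
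\end{proof}

\begin{remark} ${}$\\
1. The $DT_4$ equations make $Z$ a real analytic space with the local models $(\pi_+\kappa)^{-1}(0)$ of \cite[Theorem 3.12]{Cao}. So the real analytic gluing assumption \cite[Assumption 4.5]{Cao} holds for every $\M_c$ in Theorem \ref{thm:inst}, with Kuranishi maps understood as in Cao's theorem. The $C^\infty$ version is due to Borisov and Joyce.\\
2. The trace-free part of \eqref{DT4} is the $Spin(7)$ instanton equation. Replace in it the $Spin(7)$ structure of $X$ by a sufficiently close one, which may have torsion. This is a $C^1$-small change of the Fredholm section near $Z$. Since Fredholm maps are locally proper, the solutions in a fixed small neighbourhood of $Z$ remain compact. Their Euler class, in the homology of that neighbourhood, is still $[\M_c]^{vir}$.
\end{remark}

\subsection{Examples}
On any Calabi-Yau four-fold, the structure sheaves of points form the moduli space $M=X$. We may take $Y=M$, $a=0$ and $\kappa=0$. So $[M]^{vir}$ is Poincar\'e dual to the Euler class of $\wedge^2_+TX$. This is $\pm c_3(X)$ by the calculation in \cite[Section 8.4]{Cao}, which uses only the $SU(4)$ structure. A smooth sextic in $\mathbb P^5$ has $c_3=-70H^3$. By Theorem \ref{thm:inst}, it is a compact component of a moduli space of instantons on itself, with non-zero virtual class.

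If $H^1(\cO_X)=0$, then $\Ext^1(I,\cO_X)=0$ for every ideal sheaf $I$ of finite colength, so the inclusion $I\to\cO_X$ deforms with $I$. Hence the Douady spaces of points are compact moduli spaces. Theorem \ref{thm:main} gives them deformation invariant virtual classes even when $X$ is not K\"ahler.

\end{document}
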